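\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheoremstyle{numfirst}{8pt}{8pt}{\itshape}{}{\bfseries}{.}{ }{(\thmnumber{#2})\thmname{ #1}}
\theoremstyle{numfirst}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\re}[1]{\textbf{\textup{(\ref{#1})}}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cx}{\C^\times}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
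\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf When universal classes generate the\smallskip\\
cohomology ring of the moduli of Higgs bundles}
\bigskip

\noindent
Atiyah and Bott \cite{ab} proved that the cohomology ring of the stack of
semistable bundles on a curve is generated by {\em universal classes},
whatever the rank $r$ and degree $d$. For Higgs bundles, possibly with a pole
of order $n$, the same was proved by Hausel and Thaddeus \cite{ht} in rank 2 and
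odd degree. Markman extended their theorem to all coprime $r$ and $d$, first
with rational and then with integer coefficients \cite{m1,m2}.

Less is known when $r$ and $d$ have a common factor. Daskalopoulos, Weitsman,
Wentworth and Wilkin \cite{dwww} proved the theorem in rank 2 and even degree.
Cliff, Nevins and Shen \cite{cns} showed that it fails for structure groups with
disconnected center, and recorded the expectation that it holds for groups such
as ${\rm GL}(r)$. More recently Davison, Hennecart, Kinjo, Schiffmann and
Vasserot \cite{dhksv} identified the part of the {\em Borel--Moore homology}
spanned by universal classes with affinized BPS cohomology; see \cite{dh} for
quivers. As the stack is singular, this does not decide the question for the
cohomology ring.

This paper decides it for every genus, rank, degree and order of pole. If a pole
is allowed, the universal classes always generate. If not, and the genus is at
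least 2, they generate exactly when $\gcd(r,d)\le2$ or $r=3$. Thus the theorem
survives in non-coprime cases of arbitrarily large rank, such as $(r,d)=(2k,2)$,
but the expectation above is false. Nor does the answer depend on the greatest
common divisor alone: it is positive for $(3,0)$ and negative for $(6,3)$.

The idea is to study Higgs bundles together with a nilpotent endomorphism. They
have a cohomology theory in which every class extends from the semistable locus,
and in which ordinary cohomology appears as the contribution of the zero
endomorphism. The problem is then to remove the contributions of the other
Jordan types. The function defining this theory, and the two descriptions of it
which we compare, come from dimensional reduction \cite{dav,kin}; a version with
nilpotent supports is studied for quivers in \cite{jn}. The Jordan
stratification is Schiffmann's \cite{sch,ms}, and pushing forward from spaces of
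flags to span the homology of a nilpotent cone is the method of Sala and
Schiffmann \cite{ss}.

{\em Outline of the paper.}
Section \ref{statement} states the results. Section \ref{framed} treats the case
with a pole, which is the easy one, and bounds the weights in all cases. The
next three sections set up the tools: \S\ref{endo} the cohomology theory,
\S\ref{flags} a supply of classes in it, and \S\ref{jordan} the Jordan
stratification. Section \ref{generation} proves the generation theorem where it
is true. Section \ref{failure} constructs a class which is not universal in the
smallest remaining cases, and \S\ref{raise} passes from these to all the others.

{\em Notation and conventions.}
We fix a smooth complex projective curve $C$ of genus $g$ and a point $p\in C$,
and put $K(n)=K\otimes\cO(np)$ for $n\ge0$. A symplectic basis of $H^1(C)$ is
denoted $e_1,\dots,e_{2g}$, and the class of a point is $\sigma=e_je_{j+g}$. The
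{\em class} of a coherent sheaf is $[E]=(\rk E,\deg E)$. We write
$$\al=(r,d)=m\al_0,\qquad m=\gcd(r,d),\qquad \al_0=(r_0,d_0),$$
and $(r,d)\wedge(r',d')=rd'-r'd$, so that the Euler form is
$\chi(\al,\al')=(1-g)rr'+\al\wedge\al'$. The stacks of bundles and of coherent
sheaves of class $\al$ are $\Bun(\al)$ and $\Coh(\al)$. Our stacks of finite
type are all quotient stacks, and their topology and Hodge theory are those of
the Borel construction. Coefficients are rational except where noted.
Harder--Narasimhan is abbreviated to HN.

\section{Statement of results}\label{statement}

Let $\cH_n(\al)$ be the stack of semistable Higgs bundles $(E,\phi)$ with
$[E]=\al$ and $\phi\in H^0(\End E\otimes K(n))$. When $m=1$ it is the product
of $B\cx$ with the moduli space considered in \cite{ht}.

The {\em universal classes} of a family of sheaves on $C$ are the K\"unneth
components of its Chern character. A polynomial in them will also be called
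universal. By \cite[\S2]{ab}, $H^*(\Bun(\al))$ is the free graded-commutative
algebra on the components of positive degree of $\ch_1,\dots,\ch_r$, and
$H^*(\Bun(\al);\Z)$ is torsion-free. So the universal classes generate if and
only if the {\em Kirwan map}
$$\kappa:H^*(\Bun(\al))\longrightarrow H^*(\cH_n(\al))$$
is surjective. Here is the main result.

\begin{thm}\label{main}
The rational cohomology ring of $\cH_n(r,d)$ is generated by the universal
classes if and only if at least one of the following holds:
$$\text{\rm(a) } n>0;\qquad \text{\rm(b) } g\le1;\qquad
\text{\rm(c) } \gcd(r,d)\le2;\qquad \text{\rm(d) } r=3.$$
\end{thm}

In the first case more is true.

\begin{thm}\label{pole}
If $n>0$, then for all $r$ and $d$ the integral cohomology of $\cH_n(r,d)$ is
torsion-free, and $\kappa$ is surjective with integer coefficients.
\end{thm}

For $n=0$ our argument uses weights, so it says nothing about torsion. Nor do we
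give a complete set of generators in the cases where the universal classes are
not enough.

The case $n=0$, $g\le1$ can be disposed of at once. Since $\deg K\le0$, a Higgs
field preserves the HN filtration of $E$. So $(E,\phi)$ is semistable if and
only if $E$ is. Scaling $\phi$ to zero reduces the statement to the theorem of
Atiyah and Bott.

\section{Framed Higgs bundles}\label{framed}

In this section the stack is approximated by a space of framed objects, as in
\cite{dm}. To that space we apply the diagonal argument of Ellingsrud--Str\o mme
\cite{es}, Beauville \cite{bea} and Markman \cite{m1,m2}.

Let $\varpi:S\to C$ be the ruled surface obtained by adding a section $C_\infty$
to the total space of $K(n)$. Higgs bundles are the same as pure 1-dimensional
sheaves $F$ on $S$ whose support misses $C_\infty$, and for a suitable
polarization the two notions of semistability agree \cite{sim}. The
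correspondence is given by the exact sequence
\begin{equation}\label{spectral}
0\longrightarrow\varpi^*(E\otimes K(n)^{-1})(-C_\infty)\longrightarrow
\varpi^*E\longrightarrow F\longrightarrow0.
\end{equation}
Choose $t$ so that $E(tp)$ is globally generated and has $H^1=0$ for all
$(E,\phi)\in\cH_n(\al)$, and let $\cE=\varpi^*\cO(-tp)^{\oplus l}$. A {\em
framing} of a semistable 1-dimensional sheaf $F$ is a nonzero map $v:\cE\to F$
whose image lies in no proper subsheaf of the same slope. Framed sheaves are the
stable pairs of \cite{lin} for a small parameter, so those with given Hilbert
polynomial have a fine projective moduli space. Let $X$ be the open subset
consisting of framed Higgs bundles of class $\al$. It is proper over the coarse
moduli space of Higgs bundles, hence over the Hitchin base \cite{nit}. The
action of $\cx$ scaling $\phi$ covers an action on this base with positive
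weights.

\begin{lem}\label{weights}
For $l$ large compared with $j$, the map $H^j(\cH_n(\al))\to H^j(X)$ is
injective, with any coefficients. The weights of $H^j(\cH_n(\al);\Q)$ are at
most $j$.
\end{lem}

\begin{proof}
The framings for which $\C^l\to H^0(E(tp))$ is onto form an open subset of $X$.
It is a bundle of highly connected Stiefel manifolds over $\cH_n(\al)$, which
proves the first statement. Because of the $\cx$-action, $X$ has the cohomology
of its fiber over the origin of the Hitchin base. That fiber is projective,
which proves the second.
\end{proof}

\begin{proof}[Proof of \re{pole}]
Let $F'$ and $F$ be semistable of the same slope, with $F$ missing $C_\infty$.
Then $F\otimes K_S^{-1}\cong F\otimes\varpi^*\cO(np)$ is semistable of larger
slope, so $\Ext^2(F',F)=0$ by Serre duality. In particular $X$ is smooth, of
dimension $\chi(\cE,F)-\chi(F,F)$. Let $\overline X$ be a projective equivariant
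resolution of its closure which is an isomorphism over $X$.

Take coefficients in any prime field. The fixed set of $X$ is compact, and a
point of $\overline X$ lies in $X$ if and only if its limit at $0$ does. So $X$
is an open union of Bia\l ynicki-Birula cells. Their decomposition is perfect
over every field \cite{fra}, so $H^*(\overline X)\to H^*(X)$ is surjective.

For $(F',v')\in\overline X$ and $(F,v)\in X$, let $I'$ be the complex
$\cE\to F'$ in degrees $0$ and $1$. There is a triangle
$$R\Hom(F',F)\longrightarrow R\Hom(\cE,F)\longrightarrow R\Hom(I',F).$$
The middle term lies in degree $0$, and $\Ext^2(F',F)=0$. Moreover $\Hom(F',F)$
injects in $\Hom(\cE,F)$, since $v'$ is a framing. Hence the spaces $\Hom(I',F)$
form a vector bundle $V$ of rank $\dim X$ on $\overline X\times X$. The image of
$v$ is a section of $V$, vanishing where $v$ factors through a map $F'\to F$.
Such a map is onto because $v$ is a framing, so it is an isomorphism. The same
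reasoning applies to families, so the zero scheme is the reduced diagonal.

Therefore the restriction to $X$ of any $a\in H^*(\overline X)$ is the integral
of $a\cdot c_{\rm top}(V)$ over $\overline X$. By \re{spectral}, the Chern
classes of $V$ are pulled back from $\overline X\times\Bun(\al)$. So
$H^*(\Bun(\al))$ surjects on $H^*(X)$, and by \re{weights} $\kappa$ is
surjective over every prime field.

As $H^*(\Bun(\al);\Z)$ is torsion-free, every class on $\cH_n(\al)$ modulo a
prime now lifts to $\Z$. So there is no torsion. In each degree the integral
cokernel of $\kappa$ is finitely generated and vanishes modulo every prime, so
it is zero.
\end{proof}

From now on $n=0$ and $g\ge2$, and we write $\cH(\al)$, or just $\cH$, for
$\cH_0(\al)$.

\section{Higgs bundles with an endomorphism}\label{endo}

Let $\cB\subset\Bun(\al)$ be an open substack of finite type, containing the
underlying bundles of all points of $\cH$. Choose an effective divisor $D$ with
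$H^0(\End E(-D))=0$ for all $E\in\cB$. Then $R\Gamma(\End E)$ is represented by
the coboundary map of vector bundles on $\cB$,
$$\delta:V_0=H^0(\End E|_D)\longrightarrow V_1=H^1(\End E(-D)).$$
Let $Y$ be the total space of $V_1^*\oplus V_0$. It is the smooth stack of
triples $(E,\phi,f)$ with $\phi\in H^0(\End E\otimes K(D))$ and $f\in V_0$. On
it there is the function
$$w(E,\phi,f)=\langle\phi,\delta f\rangle=\Res_D\tr(f\phi).$$
The derivative of $w$ along $V_0$ vanishes when $\phi$ has no pole, and the
derivative along $V_1^*$ vanishes when $f$ extends to an endomorphism of $E$.
The derivative along $\eta\in H^1(\End E)$ is then
$\pm\langle\phi,[\eta,f]\rangle$. So the critical set $\Crit$ consists of Higgs
bundles with an endomorphism $f$ commuting with $\phi$. It lies in $w^{-1}(0)$.

Let $A=\{\Real w\le0\}\subset Y$, and let $\Q_A$ be its constant sheaf, extended
by zero. For $Z\subset w^{-1}(0)$ locally closed, consider the cohomology with
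supports
$$H_Z=H^*_Z(Y,\Q_A).$$
It is a module over $H^*(Z)$. For $Z'$ closed in $Z$ there is a long exact
sequence $H_{Z'}\to H_Z\to H_{Z\setminus Z'}$. Near a regular point of
$w^{-1}(0)$ the set $A$ is a half-space, so $H_Z$ depends only on $Z\cap\Crit$.
In fact, if $i$ is the inclusion of $w^{-1}(0)$, then $i^!\Q_A$ is the complex of
vanishing cycles, in the description dual to that of \cite[\S8.6]{ks}. This
complex and the natural map $i^!\Q_Y\to i^!\Q_A$ lift to mixed Hodge modules
\cite{sai}. So for algebraic $Z$ the groups $H_Z$ have mixed Hodge structures,
compatible with the exact sequences.

Let $\cN\subset V_0$ be the stack of pairs $(E,f)$ with $f$ a nilpotent
endomorphism of $E\in\cB$. Given locally closed substacks $N$ of $\cN$ and $\cU$
of the stack of Higgs bundles over $\cB$, put
$$H(N,\cU)=H_Z,\qquad
Z=\{(E,\phi,f)\in\Crit\mid(E,f)\in N,\ (E,\phi)\in\cU\}.$$
When no condition is imposed on $\phi$ we write $H(N)$. Scaling $\phi$ retracts
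both $Y$ and $A$ onto $V_0$, so
\begin{equation}\label{bm}
H(N)\cong H^*_N(V_0)
\end{equation}
is the Borel--Moore homology of $N$, regraded. Its weights in degree $j$ are at
least $j$, and classes in the part of weight $j$ will be called {\em pure}. By
strictness, a pure class which vanishes on an open subset comes from a pure
class on the complement.

The other groups we need are computed by localization. Let
$\be=(\be_1,\dots,\be_k)$ be a sequence of classes with sum $\al$. A {\em flag of
type $\be$} is a chain of subsheaves $0=E_0\subset\dots\subset E_k=E$ whose
quotients $B_i=E_i/E_{i-1}$ have classes $\be_i$. Call it {\em regular} if
$\bigoplus B_i$ is a bundle belonging to $\cB$. Fix $e=0$ or $1$. Let $Y^+$
parametrize points of $Y$ with a regular flag such that $\phi$ preserves each
$E_i$, and $f$ takes $E_i|_D$ to $E_{i-e}|_D$. If $f$ extends to an
endomorphism, it then takes $E_i$ to $E_{i-e}$ everywhere, by the choice of $D$.
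Let $Y^0$ parametrize the corresponding graded objects, with
$f:B_i|_D\to B_{i-e}|_D$. These are smooth stacks, with maps
$$Y^0\stackrel{q}{\longleftarrow}Y^+\stackrel{\iota}{\longrightarrow}Y,$$
and direct sum gives a section of $q$. Let $c=\dim Y-\dim Y^+$. Let $\Crit^+$ and
$\Crit^0$ be the inverse images of $\Crit$. Finally let $\Omega\subset Y^0$ be
the inverse image of $A$ if $e=0$, and let $\Omega=\Crit^0$ if $e=1$.

The next lemma is a real form of hyperbolic localization \cite{bra}.

\begin{lem}\label{hyp}
The natural map $\Q[-2c]=Rq_*\iota^!\Q_Y\to Rq_*\iota^!\Q_A$ identifies the
target with $\Q_\Omega[-2c]$.
\end{lem}

\begin{proof}
Write $Y=Q/G$, where $Q$ is a vector bundle over a smooth open subset of a Quot
scheme and $G$ is a general linear group. Let $\lambda$ be a one-parameter
subgroup inducing weight $j-i$ on $\Hom(B_j,B_i)$. Let $s\in\cx$ act on $Q$ by
$\lambda(s)$ composed with $f\mapsto s^{-e}f$, so that $w(s\cdot x)=s^{-e}w(x)$.
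Then $Y^0=Q^0/L$ and $Y^+=Q^+/P_\lambda$. Here $Q^0$ is a union of components of
the fixed set, $Q^+$ is the set of points flowing to it as $s\to0$, and
$L\subset P_\lambda$ are the Levi and parabolic subgroups of $\lambda$. The map
$Q/P_\lambda\to Q/G$ is smooth and $P_\lambda/L$ is contractible. So it suffices
to check the analogous statement for $Q^0\leftarrow Q^+\to Q$, on the stalk at
each $z\in Q^0$.

By Luna's slice theorem there are equivariant coordinates $(v^0,v^+,v^-)$
centered at $z$, of weights zero, positive and negative. Choose gauges $|v^\pm|$
homogeneous of degree $\pm1$ for the flow. For small $\epsilon$ the coordinates
are valid on the invariant set
$$O_\epsilon=\{|v^0|\le\epsilon,\ |v^+|\,|v^-|\le\epsilon\}.$$
The stalk is the direct limit of the cohomology of the pairs
$(A\cap O_\epsilon,\ A\cap O_\epsilon\cap\{v^-\ne0\})$.

The real flow preserves $A$. It retracts the first space onto its compact subset
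$|v^\pm|\le1$, and the second onto its compact subset $|v^-|=1$. Let $\Delta^\pm$
be the unit discs in the $v^\pm$-axes. By continuity of cohomology for compact
pairs, the limit is $H^*(A\cap(\Delta^+\cup\Delta^-),A\cap\partial\Delta^-)$.
Contracting $\Delta^+$ turns this into
$$H^*(A\cap\Delta^-,\ A\cap\partial\Delta^-).$$
The same calculation holds, compatibly, with $A$ replaced by all of $Q$.

If $e=0$, then $w$ is constant on $\Delta^-$. So $A\cap\Delta^-$ is $\Delta^-$ if
$z\in A$, and is empty otherwise. If $e=1$, then by homogeneity $w$ is linear on
$\Delta^-$, and $dw_z$ vanishes in the other directions. So $A\cap\Delta^-$ is
$\Delta^-$ if $z$ is critical. Otherwise it is a half-disc, and the relative
cohomology vanishes.
\end{proof}

\begin{cor}\label{thom}
Let $W\subset\Crit^0$ be locally closed, and suppose that $\iota$ maps
$q^{-1}(W)\cap\Crit^+$ homeomorphically onto a locally closed $Z\subset\Crit$.
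Then there is an isomorphism of $H^*(W)$-modules
$$H_Z\cong H^{*-2c}_W(\Omega).$$
In particular, if $e=1$ and $W$ is open in $\Crit^0$, then $H_Z$ is freely
generated over $H^*(W)$ by the Thom class of $\iota$.
\end{cor}

\begin{proof}
Take cohomology with supports in $W$ in \re{hyp}, and use base change.
\end{proof}

The simplest case is $k=e=1$. Writing $\cN_0\subset\cN$ for the locus $f=0$, it
gives
\begin{equation}\label{zero}
H(\cN_0,\cH)\cong H^*(\cH),
\end{equation}
up to a shift in degree and the corresponding Tate twist. Like \re{bm}, this is
induced by $i^!\Q_Y\to i^!\Q_A$, so it respects mixed Hodge structures.

\section{Classes pushed forward from flags}\label{flags}

Let $\tilde\cB$ be a smooth stack, projective over $\cB$. Let $M$ be a perfect
complex on it of amplitude $[0,1]$, with a map $M\to R\Gamma(\End E)$ which is
injective on $H^0$ at every point. Put
$\pi:\tilde Y=Y\times_\cB\tilde\cB\to Y$. Let $\Lambda\subset\tilde Y$ be the
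locus where $f\in H^0(M)$, and where $\phi$ is a Higgs field annihilating the
image of $H^1(M)$ in $H^1(\End E)$. We construct a class supported on $\Lambda$.

The cone $\tilde V$ of $M\to V_0$ is a vector bundle, and $\delta$ factors as
$$V_0\stackrel{\tilde\delta}{\longrightarrow}\tilde V
\stackrel{\rho}{\longrightarrow}V_1.$$
So $w$ is pulled back from the natural quadratic form on
$\tilde V\oplus\tilde V^*$ by the section $(\tilde\delta f,\rho^*\phi)$. The zero
locus of this section is $\Lambda$.

Split $\tilde V\oplus\tilde V^*$ into positive and negative subbundles for the
real part of the form. The set where the real part is $\le0$ is then
$A'=\{|x_+|\le|x_-|\}$. Let $T\subset\tilde V$ be any complex subbundle. Scaling
$x_+$ retracts both $(A',A'\setminus0)$ and $(A',A'\setminus(T\oplus T^\perp))$
onto the negative subbundle and the complement of its zero section. Hence there
is a class in $H^*(A',A'\setminus0)$ which maps, up to sign, to the Thom class of
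$T\oplus T^\perp$ for every $T$. Fix the sign using $T=0$, and let
$\theta\in H^*_\Lambda(\pi^{-1}A)$ be the pullback. For $x\in H^*(\tilde\cB)$ put
$$\cl x=\pi_*(x\theta)\in H_{\pi(\Lambda)},$$
where $\pi_*$ is the Gysin map of $\pi$, tensored with $\Q_A$.

\begin{lem}\label{lead}
Suppose that $\{f\in H^0(M)\}\subset V_0\times_\cB\tilde\cB$ maps into a closed
$N\subset\cN$. Suppose that it does so bijectively over a smooth irreducible open
subset of $N$ of dimension $\dim\tilde\cB+\chi(M)$. Then $\cl x\in H(N)$
restricts on this subset to a fixed positive multiple of $x$ times the
fundamental class. If $x$ is pure, so is $\cl x$.
\end{lem}

\begin{proof}
Take $T=0$. Under \re{bm}, $\cl x$ becomes the push-forward of $x$ times the
localized Euler class of the section $\tilde\delta f$. Over the open subset, the
zero locus of this section has the expected dimension.
\end{proof}

The main example is the stack $\tilde\cB$ of all flags of type $\be$. It is
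smooth of dimension $-\sum_{i\le j}\chi(\be_j,\be_i)$. Let $M$ be the complex of
filtered homomorphisms taking each $E_i$ to $E_{i-1}$, an iterated extension of
the $R\Hom(B_j,B_i)$ for $i<j$. Then
\begin{equation}\label{dim}
\dim\tilde\cB+\chi(M)=-\sum_i\chi(\be_i,\be_i).
\end{equation}
We write $\cl x_\be$ for the resulting classes.

\begin{lem}\label{support}
At every point of $\Lambda$, the Higgs field preserves the flag. Over the regular
flags, $\theta$ maps up to sign to the Thom class of $Y^+$, defined with $e=1$.
\end{lem}

\begin{proof}
The map $R\Hom(E/E_i,E_i)\to R\Gamma(\End E)$ factors through $M$. So on
$\Lambda$ the field $\phi$ annihilates $\Ext^1(E/E_i,E_i)$. By Serre duality the
induced map $E_i\to(E/E_i)\otimes K$ is zero.

Over the regular flags, $M$ is represented by the subbundles $V_0'\subset V_0$
and $V_1'\subset V_1$ formed from the endomorphisms lowering the flag. Hence
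$\tilde V=(V_0\oplus V_1')/V_0'$. For $T=V_1'$, the section
$(\tilde\delta f,\rho^*\phi)$ is transverse to $T\oplus T^\perp$, and the inverse
image is $Y^+$.
\end{proof}

In particular, for the trivial flag, $\cl x_{(\al)}$ corresponds to $\kappa(x)$
under \re{zero}.

\section{The Jordan stratification}\label{jordan}

The {\em Jordan type} $\be$ of $(E,f)\in\cN$ is the type of the flag
$E_i=\ker f^i$. It defines finitely many strata $\cN_\be$. Order classes
lexicographically, so that a proper subsheaf always has smaller class. Say that
one type is {\em below} another if its classes $[\ker f^i]$ are at least as large
for all $i$. A {\em lower set} is a union of strata containing everything below
each of its members. Lower sets are closed, by semicontinuity of the Hilbert
polynomials of the cokernels of the $f^i$. The lowest stratum is $\cN_0$.

On $\cN_\be$, the map $f$ induces injections $B_{i+1}\to B_i$. Put
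$\nu_i=\be_i-\be_{i+1}$, with $\be_{k+1}=0$. We use two known results.

\begin{thm}\label{known}
{\rm(a) \cite[\S3]{sch}, \cite{ms}.} The stack of coherent sheaves with a
nilpotent endomorphism of type $\be$ is an iterated vector bundle stack over
$\prod_i\Coh(\nu_i)$, by the map recording the $B_i/B_{i+1}$. It has dimension
$-\sum_i\chi(\be_i,\be_i)$.

{\rm(b) \cite{hei}.} For every class $\nu$, including those of rank zero,
$H^*(\Coh(\nu))$ is generated by universal classes.
\end{thm}

The stratum $\cN_\be$ is open in the smooth irreducible stack of (a).
Restriction to an open substack of a smooth stack is surjective on pure classes.
So every pure class on $\cN_\be$ is universal in the $B_i$.

Now let $P$ be an HN polygon joining $0$ to $\al$. Let $\cU_P$ be the stack of
Higgs bundles having no invariant subsheaf whose class lies strictly above $P$.
It is open in the stack of all Higgs bundles and of finite type \cite{nit,ht}. We
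assume that it lies over $\cB$. If $P$ is a straight line, then $\cU_P=\cH$.

Call a Jordan type {\em excluded} if some $[\ker f^i]$ or
$[\im f^i]=\al-[\ker f^i]$ lies strictly above $P$. Call a class in $H(N)$ {\em
null} if it is pure and vanishes in $H(N,\cU_P)$.

\begin{prop}\label{reduce}
Let $N$ be a lower set, $\cN_\be$ a maximal stratum in it, and $a\in H(N)$ a pure
class. Then there is a class $a'$ such that $a-a'$ comes from a pure class on
$N\setminus\cN_\be$, and it can be chosen as follows.

{\rm(a)} One may always take $a'=\cl x_\be$, with $x$ universal in the $B_i$.

{\rm(b)} If $\be$ is excluded, one may take $a'$ null.

{\rm(c)} Suppose that $k=2$, that $\rk\nu_1>0$, and that $\be_2+(0,1)$ lies
strictly above $P$. If $a$ vanishes on the open part of $\cN_\be$ where $B_1/B_2$
is torsion-free, one may take $a'$ null.
\end{prop}

\begin{proof}
It suffices to find a pure $a'\in H(N)$ of the stated kind which agrees with $a$
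on $\cN_\be$.

(a) If $f$ lowers a flag of type $\be$, then $E_i\subset\ker f^i$. So the type of
$f$ is below $\be$, and equals $\be$ only when the flag is the flag of kernels.
By \re{dim} and \re{known}, Lemma \re{lead} applies.

(b) If some $[\ker f^i]$ is above $P$, the class in (a) is null, since by
\re{support} no point of $\Lambda$ lies over $\cU_P$. If some $[\im f^i]$ is
above $P$, use flags of type $(\be_k,\dots,\be_1)$ instead. If $f$ lowers such a
flag, then $\im f^{k-i}\subset E_i$. So again the type of $f$ is below $\be$,
with equality only for the flag of images. The dimension \re{dim} is unchanged.
On $\cN_\be$ the two flags have the same universal polynomials, since
$\im f^i\cong E/\ker f^i$. So \re{lead} and \re{support} apply as before.

(c) Let $\cN_{\be,s}$ be the locus where the torsion of
$B_1/B_2=\ker f/\im f$ has length $s$. The union of those with $s\ge s_0$ is
closed in $\cN_\be$. By \re{known}, $\cN_{\be,s}$ is open in an iterated vector
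bundle stack over
$$\Coh(0,s)\times\Bun(\nu_1-(0,s))\times\Coh(\be_2),$$
and has codimension $s\rk\nu_1$ in $\cN_\be$.

Let $\tilde\cB$ parametrize subsheaves $F'\subset F\subset E$ with $[F']=\be_2$
and $[F]=\be_2+(0,s)$, and let $M=R\Hom(E/F,F')$. Riemann--Roch gives
$\dim\tilde\cB+\chi(M)=\dim\cN_\be-s\rk\nu_1$. A map $f:E/F\to F'$ has type below
$\be$. If its type is $\be$, then $F'=\im f$ and the torsion has length at least
$s$, with equality only when $F$ is the saturation of $\im f$. The pure classes
on $\cN_{\be,s}$ are universal in $F'$, $F$ and $E$. By \re{lead}, each is
therefore the restriction of a class $\cl x$ supported on $\cN_{\be,s}$, on the
loci with larger $s$, and on lower types.

On $\Lambda$, Serre duality shows that $\phi$ takes $F'$ into $F\otimes K$. So
$\phi$ preserves the saturation of $F$. For $s\ge1$ this lies above $P$, so
$\cl x$ is null. Now subtract such classes for $s=1,2,\dots$ in turn; only
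finitely many $s$ occur.
\end{proof}

\section{The generation theorem}\label{generation}

We first show that classes extend from the semistable locus, following the method
of \cite{ab}.

\begin{prop}\label{extend}
If $D$ is large enough, then every class in $H^*(\cH)=H(\cN_0,\cH)$ has the same
image in $H(\cN,\cH)$ as some pure class in $H(\cN)$.
\end{prop}

\begin{proof}
Choose $P$ so that $\cU_P$ contains every Higgs bundle over $\cB$. Choose
$\cB'\supset\cB$ of finite type so that $\cU_P$ lies over $\cB'$, take $D$ large
enough for $\cB'$, and work for the moment over $\cB'$. We claim that
$H(\cN,\cU_P)\to H(\cN,\cH)$ is surjective.

Remove the unstable HN strata one at a time. It suffices to show that
$H(\cN,\cZ)\to H(\cN,\cU)$ is injective when $\cZ$ is a stratum, of type $\be$,
closed in an open union of strata $\cU$. Take $e=0$, and let $W\subset\Crit^0$ be
the locus where the $B_i$ are semistable Higgs bundles and $f$ is nilpotent. The
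HN filtration varies algebraically on $\cZ$ \cite[\S7]{ht}. It is preserved by
every endomorphism, and an endomorphism is nilpotent exactly when its graded
parts are. So \re{thom} gives $H(\cN,\cZ)\cong H^{*-2c}_W(\Omega)$.

Near the points in question $\iota$ is an embedding, since there are no nonzero
maps of Higgs bundles $B_i\to B_j$ for $i<j$. Pushing forward to $H(\cN,\cU)$ and
restricting back to $H^*_W(\Omega)$ is therefore multiplication by the Euler
class of its normal bundle. The central subgroup $\lambda\subset L$ acts
trivially on $Q^0$, and with nonzero weights on this bundle. Thus
$H^*_W(\Omega)$ is of the form $H'\otimes\Q[u]$, and the Euler class is a
polynomial in $u$ whose leading coefficient is a nonzero constant. Multiplication
by it is injective, which proves the claim.

By \re{weights} and \re{zero}, our class has weight at most its degree. By
strictness it has a lift to $H(\cN,\cU_P)$ with the same property. The
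restriction of this lift to the Higgs bundles over $\cB$ is a pure class in
$H(\cN)$.
\end{proof}

Kernels of endomorphisms of semistable Higgs bundles are semistable of the same
slope. So $H(\cN_\be,\cH)=0$ unless every $\be_i$ is a multiple of $\al_0$.

\begin{lem}\label{strata}
If every $\be_i$ is a multiple of $\al_0$, then $H(\cN_\be,\cH)$ is a free module
of rank one over $\bigotimes_iH^*(\cH(\nu_i))$, generated by the restriction of
$\cl1_\be$.
\end{lem}

\begin{proof}
Take $e=1$. Let $W\subset\Crit^0$ be the open set of chains of injections
$B_k\to\dots\to B_1$ of semistable Higgs bundles. A point of $\Crit^+$ over $W$
is semistable, and its flag is the flag of kernels. So \re{thom} and
\re{support} apply. Finally, degenerating the filtered object $B_1$ to its
associated graded retracts $W$ onto $\prod_i\cH(\nu_i)$.
\end{proof}

Let $\cN'=\cN\setminus\cN_0$.

\begin{cor}\label{inject}
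Suppose that $\kappa$ is surjective for the classes $j\al_0$ with $j<m$ and
$j\le\max(1,m-2)$. Then for every lower set $N$ the maps
$$H(N,\cH)\to H(\cN,\cH),\qquad H(N\cap\cN',\cH)\to H(\cN',\cH)$$
are injective, and $H(\cN)\to H(\cN',\cH)$ is surjective.
\end{cor}

\begin{proof}
Since $\sum i\nu_i=\al$, the hypothesis covers every $\nu_i$ occurring in
\re{strata} for $f\ne0$. So for each stratum other than $\cN_0$, the group
$H(\cN_\be,\cH)$ is spanned by restrictions of classes $\cl x_\be$. These are
defined on every lower set containing $\cN_\be$. Hence, as the strata are added
one at a time, all the long exact sequences break into short ones.
\end{proof}

\begin{thm}\label{positive}
If $m\le2$ or $r=3$, then $\kappa$ is surjective.
\end{thm}

\begin{proof}
Treat $m=1$ first, so that the hypothesis of \re{inject} holds in every case. Let
$P$ be the straight line, and let $y\in H^*(\cH)$. By \re{extend}, there are a
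nonempty lower set $N$ and a pure class $a\in H(N)$ having the same image as $y$
in $H(\cN,\cH)$. Choose $N$ minimal. By \re{inject}, the two classes already
agree in $H(N,\cH)$. If $N=\cN_0$, then $a$ is universal, and so is $y$.

Otherwise let $\cN_\be\ne\cN_0$ be maximal in $N$. Then $a$ vanishes in
$H(\cN_\be,\cH)$. We show that $a$ agrees on $\cN_\be$ with a null class,
contradicting minimality. If $\be$ is excluded, this is \re{reduce}(b). If not,
every $\be_i$ is a multiple of $\al_0$, and only two possibilities remain.

Suppose that $\be=(\al_0,\dots,\al_0)$. On $\cN_\be$ all the $B_i$ are
isomorphic, so in \re{reduce}(a) we may take $x$ to be universal in $B_1=E_1$
alone. By \re{strata}, $x$ vanishes in $H^*(\cH(\al_0))$. At a point of $\Lambda$
over $\cH$, the subsheaf $E_1$ is invariant and has the slope of $E$, so it is a
semistable Higgs bundle. Hence $x$ vanishes on this part of $\Lambda$, and
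$\cl x_\be$ is null.

Suppose that $r=3$ and $\be=(2\al_0,\al_0)$. Then $\nu_1=\nu_2=\al_0$ has rank 1.
On the part of $\cN_\be$ where $B_1/B_2$ is torsion-free, $a$ is pulled back from
$\Bun(\al_0)^2$. But in rank 1, $\kappa$ is an isomorphism. So \re{strata} shows
that $a$ vanishes there, and \re{reduce}(c) applies.
\end{proof}

For $m=1$ this recovers the rational form of Markman's theorem.

\section{A class which is not universal}\label{failure}

\begin{thm}\label{negative}
The map $\kappa$ is not surjective if $m=3$ and $r_0\ge2$, or if $m=4$ and
$r_0=1$.
\end{thm}

The obstruction lies on a single unstable stratum, where two stable Higgs bundles
$B_1$ and $B_2$ are joined by a map $f:B_2\to B_1$. The point is that the
universal classes of the image of $f$ cannot be expressed through those of $B_1$
and $B_2$.

We first choose classes $\tau'$ and $\tau''$, of ranks $a\ge b\ge1$, such that
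$$\al=\tau'+\tau''+2\al_0,\qquad \al_0\wedge\tau'=\tau''\wedge\al_0=1.$$
If $m=4$, tensor with a line bundle so that $\al_0=(1,0)$, and take $\tau'=(1,1)$
and $\tau''=(1,-1)$. If $m=3$, let $\tau'$ be the solution of
$\al_0\wedge\tau'=1$ with $0<a<r_0$, and let $\tau''=\al_0-\tau'$. Dualizing all
Higgs bundles interchanges $a$ and $b$, so we may assume $a\ge b$. Note that
$a=b$ only if both are 1. Put
$$\ga_1=\tau'+\al_0,\qquad\ga_2=\tau''+\al_0,\qquad
\ga=(\ga_1,\ga_2),\qquad\be=(\al-\al_0,\al_0).$$
Let $P$ be the polygon with vertices $0,\ga_1,\al$, let $\cU=\cU_P$, and take
$\cB$ large enough that $\cU$ lies over it.

Since $\al_0\wedge\ga_1=1$ and $\al_0\wedge\ga_2=-1$, the classes $\ga_i$ are
primitive. For the same reason, the only lattice points in the parallelogram with
vertices $0,\ga_1,\al,\ga_2$ are $\ga_1$, $\ga_2$ and multiples of $\al_0$. This
has two consequences. First, $\cU=\cH\sqcup\cZ$, where $\cZ$ is the HN stratum of
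type $\ga$. Second, a Jordan type is excluded unless $[\ker f]$ lies in the
parallelogram. Hence
\begin{equation}\label{three}
\text{the only types below $\ga$ which are not excluded are $\ga$, $\be$ and
$(\al)$.}
\end{equation}

Take flags of type $\ga$ and $e=1$. Let $W\subset\Crit^0$ be the open set of maps
$f:B_2\to B_1$ between stable Higgs bundles. Let $W'\subset W$ be the locus
$f\ne0$. By \re{three}, such an $f$ is either injective or has image $I$ of class
$\al_0$. Let $W_\be\subset W'$ be the closed subset where the latter holds. A
nilpotent endomorphism of a point of $\cZ$ preserves the HN filtration, and
vanishes on its stable quotients. So \re{thom} gives compatible isomorphisms, up
to a shift,
\begin{equation}\label{onZ}
H(\cN,\cZ)\cong H^*(W),\quad H(\cN',\cZ)\cong H^*(W'),\quad
H(\cN_\be,\cZ)\cong H^*_{W_\be}(W').
\end{equation}
By \re{support}, the sign can be fixed so that the restriction of $\cl x_\ga$ to
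$\cU$ is the image of $x\in H^*(W)$. Scaling $f$ and using the coprime case of
\re{positive}, we see that $H^*(W)$ is generated by the universal classes of
$B_1$ and $B_2$.

For a family of sheaves $F$, write
$c_1(F)=u(F)+\sum_j\ep_j(F)e_j+(\deg F)\sigma$. Define a universal class $h$ of
the virtual sheaf $B_1-B_2$ by
$$h=\begin{cases}
\int_Cc_{a-b+1}&\text{if }a>b,\\
\ep_1\ep_2&\text{if }a=b\text{ and }m=3,\\
\ep_1(\ep_2\ep_{g+2}-u)&\text{if }m=4.
\end{cases}$$
Let $\xi=\ep_1(I)\in H^1(W_\be)$. The two properties of $h$ that we need are the
following.

\begin{lem}\label{hvanish}
There are universal classes $x$ and $x_0$ such that
$\cl h_\ga-\cl x_\be-\cl{x_0}_{(\al)}$ is null.
\end{lem}

\begin{proof}
If $a=b$, the divisor of $\det f$ defines a map from $\cN_\ga$ to $C$ when $m=3$,
and to $\Sym^2C$ when $m=4$. The class $c_1(B_1-B_2)$ is pulled back from the
universal divisor. For the diagonal of $C$ one has
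$\ep_1\ep_2=\ep_1\ep_{g+2}=0$ and $\ep_2\ep_{g+2}=u$. On $C^2$, with primes
marking the factors, it follows that
$\ep_2\ep_{g+2}-u=\ep_2'\ep_{g+2}''+\ep_2''\ep_{g+2}'$, and this is annihilated by
$\ep_1'+\ep_1''$. So in both cases $h$ vanishes on $\cN_\ga$.

If $a>b$, then $h$ vanishes on the part of $\cN_\ga$ where $B_1/B_2$ is a bundle,
since its rank is $a-b$. Also $\ga_2+(0,1)$ is strictly above $P$, because
$\rk\ga_2<\rk\ga_1$ and
$$(\ga_2+(0,1))\wedge\ga_1=3-(2a+b)<0.$$
So \re{reduce}(c) applies.

In every case, then, $\cl h_\ga$ is supported strictly below $\ga$, up to a null
class. Descend through the remaining strata using \re{reduce}(a), (b) and
\re{three}.
\end{proof}

\begin{lem}\label{test}
The class $\xi h\in H^*(W_\be)$ is not universal in $B_1$ and $B_2$.
\end{lem}

\begin{proof}
We test on a family with zero Higgs fields. Let $I$, $J'$, $J''$ be stable
bundles of classes $\al_0$, $\tau'$, $\tau''$, and take non-split extensions
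$$0\to I\to B_1\to J'\to0,\qquad0\to J''\to B_2\to I\to0.$$
Then $B_1$ is stable. Indeed, a destabilizing subbundle has slope between those
of $B_1$ and $J'$, so its class is $i\al_0+j\tau'$ with $0\le i\le j$. Its rank
forces $i=0$, and then it splits the extension. Dually, $B_2$ is stable. So
$B_2\to I\to B_1$ is a point of $W_\be$.

Let $J'$ vary in $\Bun(\tau')$. Let $J''$ be a fixed stable bundle tensored with
a line bundle varying in $\Bun(1,0)$. If $a>b$, let $I$ vary in $\Bun(\al_0)$; if
$a=b$, let it vary in the same way as $J''$. Let $R$ be the cohomology of the
product of these three stacks. It is a free graded-commutative algebra. Let
$R'\subset R$ be the subring generated by the universal classes of $I\oplus J'$
and $I\oplus J''$; it contains $h$.

Over the stable locus, the extension classes form vector bundles of ranks
$(g-1)ar_0+1$ and $(g-1)br_0+1$. Removing the zero section of each gives a stack
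$\cT$ mapping to $W_\be$. We must show that, in $H^*(\cT)$, the class $\xi h$ is
not in the image of $R'$.

Suppose that $a>b$. In rank $\ell>1$ the unstable bundles have codimension at
least $(\ell-1)(g-1)+1$. So everything removed has codimension at least $a$, and
$R\to H^*(\cT)$ is injective in degrees below $2a$. The degree of $\xi h$ is
$2(a-b)+1<2a$. In this range, $R'$ is generated by the components of positive
degree of $\ch_i(B_1)$ and $\ch_i(B_2)$ for $i\le a$.

Adjoin to these the classes $\ep_j(I)$ and $u(J'')$, and the components of
$\ch_i(I)$ for $a<i\le r_0$. The result is a set of free generators of $R$. For
it has the right number of elements in each degree, and from it one recovers in
turn $\ep_j(J'')$, $\ch(J'')$, $\ch(I)$ and $\ch(J')$. Now $h\ne0$ in $R$, since
$2\le a-b+1\le a$. And $\xi$ is one of the adjoined generators. Hence
$\xi h\notin R'$.

Suppose that $a=b=1$. Then $R$ is freely generated by the classes $u$ and $\ep_j$
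of $I$, $J'$ and $J''$. Give it a second grading, in which the three $\ep_1$ have
weight $1$, the three $\ep_{g+1}$ have weight $-1$, and the other generators have
weight $0$. The subring $R'$ is graded. The class $\xi h$ has weight 2 and degree
at most 4. In such degrees the kernel of $R\to H^*(\cT)$ lies in the span of the
Euler classes of the two bundles of extensions, which have weight $0$ by
Riemann--Roch. So again it suffices to show that $\xi h\notin R'$.

Set the three classes $u$ equal to zero. The image of $R'$ is then generated by
the $\ep_j(B_1)$, the $\ep_j(B_2)$, and two quadratic elements of weight $0$. So
its elements of weight 2 are divisible by $\ep_1(B_1)\ep_1(B_2)$. On the other
hand, the $\ep_j(B_1)$, $\ep_j(B_2)$ and $\ep_j(I)$ are free exterior generators.
The class $\xi h$ becomes $\ep_1(I)\,(\ep_1(B_1)-\ep_1(B_2))$ times a nonzero
element involving no $\ep_1$. This is not divisible by $\ep_1(B_1)\ep_1(B_2)$.
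\end{proof}

\begin{proof}[Proof of \re{negative}]
By \re{positive}, the hypothesis of \re{inject} holds. In particular
$H(\cN',\cU)\to H(\cN',\cH)$ is surjective, so
\begin{equation}\label{Zinj}
H^*(W')=H(\cN',\cZ)\longrightarrow H(\cN',\cU)\quad\text{is injective.}
\end{equation}
Take $x$ as in \re{hvanish}. On flags of type $\be$, let $\xi$ denote
$\ep_1(E/E_1)$; this agrees with the earlier $\xi$ on $W_\be$. By \re{three}, no
nonzero type strictly below $\be$ occurs over $\cU$. So in $H(\cN',\cU)$ the
class $\cl x_\be$ is the image of its restriction $\omega\in H(\cN_\be,\cU)$, and
$\cl{\xi x}_\be$ is the image of $\xi\omega$.

By \re{hvanish}, $\cl x_\be=\cl h_\ga$ in $H(\cN',\cU)$. The right-hand side is
supported on $\cZ$. So by \re{inject}, $\omega$ vanishes in $H(\cN_\be,\cH)$. It
therefore comes from some
$$\omega_0\in H(\cN_\be,\cZ)=H^*_{W_\be}(W').$$
By \re{Zinj}, the image of $\omega_0$ in $H^*(W')$ is $h$. Let
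$\zeta\in H^*(W')$ be the image of $\xi\omega_0$. Then $\zeta$ restricts to
$\xi h$ on $W_\be$, and maps to $\cl{\xi x}_\be$ in $H(\cN',\cU)$.

In particular $\cl{\xi x}_\be$ vanishes in $H(\cN',\cH)$. Hence its image in
$H(\cN,\cH)$ comes from a class
$$y\in H(\cN_0,\cH)=H^*(\cH).$$
Suppose that $y=\kappa(z)$. Then $\cl{\xi x}_\be-\cl z_{(\al)}$ vanishes in
$H(\cN,\cH)$. So its image in $H(\cN,\cU)$ comes from some
$\zeta'\in H(\cN,\cZ)=H^*(W)$. Restrict to $\cN'$, where $\cl z_{(\al)}$
vanishes. By \re{Zinj}, $\zeta'$ restricts to $\zeta$ on $W'$, and hence to
$\xi h$ on $W_\be$. But $\zeta'$ is universal in $B_1$ and $B_2$, contradicting
\re{test}. So $y$ is not universal.
\end{proof}

By \re{dim}, the class $y$ has degree $4(g-1)\rk\ga_1\rk\ga_2+\deg h+1$. For
$(r,d)=(6,3)$, for example, this is $36g-33$.

The failure in \re{negative} cannot be seen from the weights. In these cases
$H^*(\cH)$ injects in $H(\cN,\cH)$ by \re{inject}, and it lands in the image of
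the pure classes by \re{extend}. So its Hodge structure is pure, although the
stack is singular.

\section{Raising the rank}\label{raise}

It remains to show that, once the universal classes fail to generate, they fail
for all larger multiples of $\al_0$. This follows from the localization theorem.

\begin{prop}\label{descend}
If $m\ge2$ and $\kappa$ is surjective for $m\al_0$, then it is surjective for
$(m-1)\al_0$.
\end{prop}

\begin{proof}
Write $\cH(m\al_0)=Q/G$, where $Q$ parametrizes semistable Higgs bundles with a
basis of $H^0(E(tp))$ for some large $t$. Let $L\subset G$ be the block diagonal
subgroup with two blocks, of sizes in the ratio $m-1:1$. Let $Q^0$ be the fixed
set of its center. The points of $Q^0$ are direct sums $E'\oplus E''$, and
$$Q^0/L=\cH((m-1)\al_0)\times\cH(\al_0).$$
The ring $H^*_L(Q)$ is generated by $H^*_G(Q)$ and $H^*(BL)$. By hypothesis and
Riemann--Roch, its image in $H^*_L(Q^0)$ is universal in $E'$ and $E''$.

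Let $\Delta=\prod(x_i'-x_j'')$, where $x_i'$ and $x_j''$ are the Chern roots of
the two blocks. Suppose that a subtorus of the maximal torus fixes a point of
$Q$, and that no $x_i'-x_j''$ vanishes on it. Then its weight spaces split $E$
compatibly with the blocks, so the point lies in $Q^0$. By the localization
theorem, $H^*_L(Q)\to H^*_L(Q^0)$ is therefore an isomorphism after inverting
$\Delta$.

So for any $y\in H^*(\cH((m-1)\al_0))$, some $\Delta^iy$ is universal in $E'$ and
$E''$. Restrict to $\cH((m-1)\al_0)\times B\cx$ by fixing $E''$. Then $\Delta^iy$
becomes a polynomial in the generator of $H^2(B\cx)$, with coefficients universal
in $E'$. Its leading coefficient is $\pm y$.
\end{proof}

\begin{proof}[Proof of \re{main}]
Each of the four conditions is sufficient, by \re{pole}, the last paragraph of
\S\ref{statement}, and \re{positive}. If none holds, then $n=0$ and $g\ge2$, and
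either $r_0\ge2$ and $m\ge3$, or $r_0=1$ and $m\ge4$. In both cases $\kappa$ is
not surjective, by \re{negative} and \re{descend}.
\end{proof}

\end{document}
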